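\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dv}{div}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{deff}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Uniqueness of the blow-up at non-isolated singularities]{Uniqueness of the blow-up at non-isolated singularities for the Alt-Caffarelli functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d^*$ be the first dimension in which the Alt-Caffarelli functional has a singular minimizing cone. We prove that a minimizer in dimension $d>d^*$ has a unique blow-up, with a logarithmic rate of convergence, at all free boundary points outside a set of Hausdorff dimension at most $d-d^*-1$. Up to the same set, the singular points lie on countably many $C^{1,\log}$ manifolds of dimension $d-d^*$. No assumption is made on the blow-ups. For a class of cylindrical blow-ups, which includes the cylinders over the De Silva-Jerison cones of large dimension, we prove uniqueness at every point, also for non-minimizing solutions. The main tool is a \L ojasiewicz inequality for the Weiss energy near a cylinder.
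\end{abstract}

\maketitle

\section{Introduction}

We prove \emph{uniqueness of the blow-up at non-isolated singular points} of the one-phase Bernoulli problem. For minimizers the result requires no hypothesis on the blow-ups, and it holds outside a set whose dimension is one less than the sharp bound for the singular set. For a class of cylindrical blow-ups it holds at every point. We first fix the terminology.

The Alt-Caffarelli functional \cite{AC} on an open set $D\subset\R^d$ is
$$
\mathcal E(u):=\int_D|\nabla u|^2\,dX+\big|\{u>0\}\cap D\big|,\qquad u\ge0.
$$
Its minimizers are \emph{variational solutions}: they are non-negative, locally Lipschitz, harmonic in $\{u>0\}$, and satisfy
\begin{equation}\label{e:stat}
\int_D\big(|\nabla u|^2+\ind_{\{u>0\}}\big)\dv\xi-2\nabla u\cdot D\xi\,\nabla u=0\qquad\text{for all }\xi\in C^1_c(D;\R^d).
\end{equation}
For a variational solution set $u_{\rho,z}(X):=u(z+\rho X)/\rho$ and
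$$
W(u):=\int_{B_1}|\nabla u|^2-\int_{\de B_1}u^2+\big|\{u>0\}\cap B_1\big|.
$$
By Weiss' formula \cite{W98,W99}, $W(u_{\rho,z})$ is non-decreasing in $\rho$. As a consequence the \emph{blow-ups} at $z\in\de\{u>0\}$, that is, the limits of $u_{\rho,z}$ along sequences $\rho\to0$, are $1$-homogeneous. The point $z$ belongs to $\Sing(u)$ if no blow-up is a half-space solution $(X\cdot\nu)_+$. Let $d^*$ be the least dimension in which a minimizer can have a singular point. Then $\dim_\HH\Sing(u)\le d-d^*$ for minimizers \cite{W99}, and this is sharp. One has $5\le d^*\le7$ by \cite{CJK,JS,DJ}, and $d^*=7$ according to the recent preprint \cite{OAI}, which we do not use.

A \emph{cone with isolated singularity} is a non-zero $1$-homogeneous variational solution $b$ in $\R^n$, other than a half-space solution, such that $\Omega:=\{b>0\}\cap\Sp^{n-1}$ is a smooth domain, $b$ is smooth on $\overline\Omega$, and $|\nabla b|=1$ on $\de\Omega$. A \emph{$k$-cylinder} with \emph{cross-section} $b$ is a function which, up to a rotation, has the form
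$$
U(x,y)=b(x),\qquad (x,y)\in\R^n\times\R^k=\R^d,
$$
with $b$ a cone with isolated singularity. Its \emph{axis} is $L=\{0\}\times\R^k$. A function is \emph{$k$-symmetric} if it is invariant under the translations along some $k$-dimensional subspace.

Engelstein, Spolaor and Velichkov \cite{ESV} proved that the blow-up of a minimizer is unique as soon as one blow-up has an isolated singularity. This was extended to non-minimizing solutions by Engelstein, Restrepo and Zhao \cite{ERZ} under an integrability assumption, and to all variational solutions by Carducci and Velichkov \cite{CV}. These theorems concern isolated points of $\Sing(u)$, of which there are at most countably many. The whole singular set of a minimizer is rectifiable, by Edelen and Engelstein \cite{EE}, but to our knowledge no uniqueness theorem was available at its other points. Our main result is the following.

\begin{theo}[Uniqueness outside a lower-dimensional set]\label{t:main}
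Let $u$ be a minimizer of $\mathcal E$ in $D\subset\R^d$, and let $k:=d-d^*\ge1$. There is a set $\mathcal N$ with $\dim_\HH\mathcal N\le k-1$ such that:
\begin{enumerate}[(i)]
\item at every $z\in\Sing(u)\setminus\mathcal N$ there is a unique blow-up $U_z$, it is a $k$-cylinder, and
\begin{equation}\label{e:rate}
\|u_{\rho,z}-U_z\|_{L^\infty(B_1)}\le C_z|\log\rho|^{-\alpha}\qquad\text{for all small }\rho,
\end{equation}
where $\alpha=\alpha(d)>0$;
\item if moreover the cross-section of $U_z$ is integrable through rotations (Definition \ref{d:cond}), then $|\log\rho|^{-\alpha}$ can be replaced by $\rho^{\alpha_z}$ for some $\alpha_z>0$;
\item $\Sing(u)\setminus\mathcal N$ is contained in a countable union of $k$-dimensional $C^{1,\log}$ manifolds.
\end{enumerate}
\end{theo}

Here $C^{1,\log}$ means that the tangent plane has modulus of continuity $C|\log t|^{-\alpha}$ for some $\alpha>0$. With $d^*=7$, the points with more than one blow-up form a set of dimension at most $d-8$. We do not know whether this set is empty. Minimality is used only to know that $k$-symmetric blow-ups are $k$-cylinders, and to make $\alpha$ uniform.

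\begin{theo}[Variational solutions]\label{t:var}
Let $u$ be a variational solution and $k\ge1$. Let $\Sigma_k$ be the set of free boundary points at which every $k$-symmetric blow-up is a $k$-cylinder. Then the conclusions of Theorem \ref{t:main} hold with $\Sigma_k$ in place of $\Sing(u)$ and with $\alpha$ depending on $z$.
\end{theo}

With more information on the cross-section there is no exceptional set, and it is enough to know one blow-up.

\begin{theo}[Uniqueness of non-resonant cylinders]\label{t:cyl}
Let $U$ be a $k$-cylinder, $k\ge1$, whose cross-section $b$ is strictly stable, is non-resonant and admits strict barriers (Definition \ref{d:cond}). If $U$ is a blow-up of a variational solution at a point $z$, then it is the only one, and \eqref{e:rate} holds with $\alpha=\alpha(U)$. If $b$ is also integrable through rotations, the rate is a power of $\rho$.
\end{theo}

\begin{cor}[Cylinders of De Silva-Jerison type]\label{c:DJ}
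Let $b_n$ be the axially symmetric cone in $\R^n$ of \cite{CJK,DJ}. For every $n\ge7$ it is strictly stable and non-resonant. For all sufficiently large $n$ it also admits strict barriers, so that Theorem \ref{t:cyl} applies to all the cylinders over $b_n$.
\end{cor}

For the remaining $n\ge7$ we do not verify the barrier condition; related barriers are constructed in \cite{DJ,FTW2}.

All these results rest on one inequality. Write $\nabla_{L'}u$ for the projection of $\nabla u$ on a subspace $L'$, and define the \emph{cylindrical excess}
$$
\Exc_k(u):=\min_{\dim L'=k}\int_{B_4}|\nabla_{L'}u|^2+(X\cdot\nabla u-u)^2\,dX.
$$

\begin{theo}[\L ojasiewicz inequality near a cylinder]\label{t:loj}
For every $k$-cylinder $U$ there is $p\in(\frac12,1]$, and for every $\Lambda>0$ there are $\delta,C>0$, such that the following holds. If $u$ is a $\Lambda$-Lipschitz variational solution in $B_4$ and $\|u-U\|_{L^\infty(B_4)}\le\delta$, then
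\begin{equation}\label{e:loj}
W(u)-W(U)\le C\Exc_k(u)^p,
\end{equation}
and $W(u)=W(U)$ if $\Exc_k(u)=0$. If the cross-section of $U$ is integrable through rotations, one can take $p=1$.
\end{theo}

The closest earlier work is on minimal surfaces, and it is of two kinds.

{\it Almost everywhere results.} Simon \cite{S95} obtained uniqueness of tangent cones and tangent maps at $\HH^k$-almost every point of the top stratum. He applied the \L ojasiewicz inequality of \cite{S83} to the slices of the solution and averaged over the singular set. Theorem \ref{t:loj} follows this idea, and the vector field in its proof comes from \cite{S93}. For $k=0$, an inequality of this type for the one-phase problem is in \cite{CV}. The averaging in Theorem \ref{t:main} is done with respect to an arbitrary Frostman measure. It uses no rectifiability, and it gives an exceptional set of dimension $k-1$ instead of an $\HH^k$-null set.

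{\it Pointwise results.} Simon \cite{S94} proved uniqueness of cylindrical tangent cones whose cross-section is strictly stable, strictly minimizing, and has no Jacobi fields of certain integer degrees. Two resonant cases were settled in \cite{Sz,FTW1}. The hypotheses of Theorem \ref{t:cyl} are modeled on Simon's, but the cross-section need not be integrable. The use of barriers to exclude concentration on the axis goes back to \cite{Sz,ES}, and the final iteration resembles that of \cite{CM}.

\subsection{Sketch of the proof and plan of the paper}
Section \ref{s:prel} collects the preliminaries. In Section \ref{s:loj} we prove Theorem \ref{t:loj}. A solution close to a cylinder may be very irregular near the axis. However, \eqref{e:stat} shows that its Weiss energy equals, up to an error of order $\Exc_k(u)$, an average of the energies of spherical slices at unit distance from the axis. These slices are smooth, and a \L ojasiewicz-Simon inequality (Appendix \ref{s:app}) applies to them.

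In Section \ref{s:main} we prove Theorems \ref{t:main} and \ref{t:var}. The excess is controlled by the drop of the Weiss energy at $k+1$ points in general position. A measure of dimension larger than $k-1$ supplies such points at a positive proportion of the scales. Along those scales, \eqref{e:loj} becomes a recursive inequality for the mean of the energy.

In Section \ref{s:cyl} we prove Theorem \ref{t:cyl}, by showing that under its hypotheses the drop of the energy at a single point is enough. Section \ref{s:DJ} contains the proof of Corollary \ref{c:DJ}.

\section{Notations and preliminary results}\label{s:prel}

\subsection{Notations}
We write $\cS_\Lambda(D)$ for the class of $\Lambda$-Lipschitz variational solutions in $D$. Our statements are local, so we always work in such a class, and constants may depend on $d$ and $\Lambda$. We set $\nabla u:=0$ on $\{u=0\}$, $u_\rho:=u_{\rho,0}$, and
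$$
h_z:=(X-z)\cdot\nabla u-u,\qquad h:=h_0.
$$
When a cylinder $U(x,y)=b(x)$ with axis $L$ is fixed, we write
$$
r:=|x|,\qquad\theta:=x/r,\qquad g:=x\cdot\nabla_xu-u=h-y\cdot\nabla_yu.
$$
We fix a smooth extension $\tilde b$ of $b|_\Omega$ to $\Sp^{n-1}$ which is negative outside $\overline\Omega$. Since $b$ is singular only at the origin, $U$ is invariant only in the directions of $L$.

\subsection{Compactness and regularity}
We use the following known facts. The first two are due to Kriventsov and Weiss \cite{KW}; see also \cite[Section 2]{CV}. Here $B$ is a ball.
\begin{enumerate}
\item[(P1)] A bounded sequence $u_j\in\cS_\Lambda(B)$ has a subsequence converging uniformly and in $H^1_{loc}$ to some $u\in\cS_\Lambda(B)$. If $u\not\equiv0$, the positivity sets converge in $L^1_{loc}$ and locally in the Hausdorff distance.
\item[(P2)] Let $\Theta(z):=\lim_{\rho\to0}W(u_{\rho,z})$. If $\Theta<|B_1|$ at all the free boundary points in $B$, then $u$ is a viscosity solution in $B$. That is, if $\varphi$ is smooth and vanishes at a free boundary point $z$, then $\varphi\le u$ near $z$ implies $|\nabla\varphi(z)|\le1$, and $\varphi_+\ge u$ near $z$ implies $|\nabla\varphi(z)|\ge1$.
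\item[(P3)] If $u_j\in\cS_\Lambda(B)$ converge to a cylinder $U$, then on every compact subset of $B\setminus L$ we have, for large $j$, $u_j=(\tilde u_j)_+$ with $\tilde u_j\to r\tilde b(\theta)$ in $C^6$, and $|\nabla\tilde u_j|=1$ on the free boundary.
\end{enumerate}
To see (P3), note that near a regular point of $U$ the densities of $u_j$ are smaller than $|B_1|$, by monotonicity. So the $u_j$ are viscosity solutions there, and they are flat by (P1). The uniform estimates then follow from \cite{DS} and \cite{KN}. By (P1) we also have $W(U)=\Theta(z)$ for every non-zero blow-up $U$ at $z$.

\subsection{Jacobi fields}
Where the free boundary of $u$ is smooth, let $\nu=-\nabla u$ be its outer normal and $H:=-\de_{\nu\nu}u$, the derivatives being taken from $\{u>0\}$. A \emph{Jacobi field} is a solution, smooth up to the regular part of the free boundary, of
$$
\Delta w=0\quad\text{in }\{u>0\},\qquad\de_\nu w=Hw\quad\text{on }\de\{u>0\}.
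$$
Since $|\nabla u|=1$ on the free boundary, there $D^2u\,\nabla u=-H\nabla u$. Together with $\nabla h=D^2u\,X$, this shows that $h$ and the partial derivatives of $u$ are Jacobi fields. Let $K\Subset K'\Subset B\setminus L$ be open, and let $u$ be close enough to a cylinder. By (P3) and the Schauder estimates for the Robin problem, every Jacobi field on $u$ satisfies
\begin{equation}\label{e:schauder}
\|w\|_{C^{2,1/2}(K\cap\{u>0\})}\le C\|w\|_{L^2(K'\cap\{u>0\})},
\end{equation}
with $C$ independent of $u$.

For a cone $b$ with isolated singularity in $\R^n$, let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $-\Delta_\theta$ in $\Omega$ with the boundary condition $\de_\nu\phi=H\phi$. Then $r^m\phi(\theta)$ is a Jacobi field exactly when $\phi$ is an eigenfunction with eigenvalue $m(m+n-2)$.

\begin{deff}\label{d:cond}
The cone $b$
\begin{enumerate}[(a)]
\item is \emph{integrable through rotations} if every $1$-homogeneous Jacobi field has the form $Ax\cdot\nabla b$ with $A$ antisymmetric;
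\item is \emph{strictly stable} if $\lambda_1>-(n-2)^2/4$;
\item is \emph{non-resonant} if every $0$-homogeneous Jacobi field has the form $c\cdot\nabla b$, and no non-zero Jacobi field is homogeneous of degree $-\ell$ for an integer $1\le\ell<\frac{n-2}2$;
\item \emph{admits strict barriers} if there are Lipschitz functions $b^\pm\ge0$ on $\R^n$, each the positive part of a smooth function having $0$ as a regular value, such that $\lambda b^\pm(\cdot/\lambda)\to b$ as $\lambda\to0$,
$$
\pm\Delta b^\pm\le0\ \text{ in }\{b^\pm>0\},\qquad\pm(|\nabla b^\pm|-1)\le0\ \text{ on }\de\{b^\pm>0\},
$$
and, for some $c>0$ and $0<\gamma<\frac{n-2}2$,
$$
b^+-b\ge c(1+r)^{-\gamma}\ \text{ in }\{b>0\},\qquad b-b^-\ge c(1+r)^{-\gamma}\ \text{ in }\{b^->0\}.
$$
\end{enumerate}
\end{deff}

Condition (a) is the one used in \cite{ERZ}. Condition (d) plays the role of strict minimality. If $b$ is minimizing and strictly stable, the smooth minimizers on the two sides of $b$ constructed in \cite[Theorem 1.1]{DJS} approach $b$ at one of two possible rates, and they are strict barriers when both have the slower one.

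\subsection{An averaged Weiss energy}
Weiss' formula reads $\frac d{d\rho}W(u_{\rho,z})=2\rho^{-d-2}\int_{\de B_\rho(z)}h_z^2$. For a free boundary point $z$ we set
$$
e(z,\rho):=\frac{d+2}{\rho^{d+2}}\int_0^\rho\big(W(u_{t,z})-\Theta(z)\big)\,t^{d+1}\,dt,
$$
so that $0\le e(z,\rho)\le W(u_{\rho,z})-\Theta(z)\le C$. An integration by parts gives $\de_\rho e=2(d+2)\rho^{-d-3}\int_{B_\rho(z)}h_z^2$. Hence $e$ is non-decreasing in $\rho$ and
\begin{equation}\label{e:drop}
\rho^{-d-2}\int_{B_\rho(z)}h_z^2\le e(z,2\rho)-e(z,\rho).
\end{equation}
Since $\de_tu_{t,z}(X)=t^{-2}h_z(z+tX)$, we also have
\begin{equation}\label{e:drift}
\|u_{t,z}-u_{\rho,z}\|^2_{L^2(B_1)}\le C\rho^{-d-2}\int_{B_\rho(z)}h_z^2\qquad\text{for }\rho/8\le t\le\rho.
\end{equation}

\begin{lemma}\label{l:uniq}
If $e(z,\rho)=O(|\log\rho|^{-q})$ with $q>1$, then the blow-up at $z$ is unique and \eqref{e:rate} holds with $\alpha=\frac{q-1}{d+2}$. If $e(z,\rho)=O(\rho^c)$ with $c>0$, the rate is a power of $\rho$.
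\end{lemma}

\begin{proof}
Let $e_j:=e(z,2^{-j})$. Then $\sum_{J\le j<2J}(e_j-e_{j+1})^{1/2}\le(Je_J)^{1/2}\le CJ^{(1-q)/2}$. Summing over $J,2J,4J,\dots$ and using \eqref{e:drop} and \eqref{e:drift}, we see that $u_{\rho,z}$ converges in $L^2(B_1)$ at the rate $|\log\rho|^{(1-q)/2}$. For uniformly bounded and uniformly Lipschitz functions, $\|f\|_{L^\infty(B_1)}\le C\|f\|_{L^2(B_1)}^{2/(d+2)}$, which gives \eqref{e:rate}. In the second case we sum a geometric series instead.
\end{proof}

\begin{lemma}\label{l:seq}
Let $p\in(\frac12,1]$ and $C_0\ge a_0\ge a_1\ge\dots\ge a_J\ge0$, with $a_{j+1}\le C_0(a_j-a_{j+1})^p$ for $j<J$. Then, with constants depending only on $C_0$ and $p$, we have $a_j\le Cj^{-p/(1-p)}$ if $p<1$, $a_j\le C2^{-cj}$ if $p=1$, and
$$
\sum_{j<J}(a_j-a_{j+1})^{1/2}\le Ca_0^{1-\frac1{2p}}.
$$
\end{lemma}

\begin{proof}
Let $\delta_j:=a_j-a_{j+1}$. Then $a_j=a_{j+1}+\delta_j\le C\delta_j^p$, which gives the decay for $p=1$. For $p<1$ and $a_{j+1}>0$, convexity gives $a_{j+1}^{1-1/p}-a_j^{1-1/p}\ge c\,a_j^{-1/p}\delta_j\ge c$. Finally, for $a_j>0$, concavity gives $a_j^{1-1/(2p)}-a_{j+1}^{1-1/(2p)}\ge c\,a_j^{-1/(2p)}\delta_j\ge c\,\delta_j^{1/2}$.
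\end{proof}

\section{Proof of Theorem \ref{t:loj}}\label{s:loj}

We call \emph{weight} a smooth function $F$ of $(r^2,y)$ supported in $\{r\le2,\ |y|\le2\}\subset B_3$. For $u\in\cS_\Lambda(B_4)$ and $v\colon\Sp^{n-1}\to[0,\infty)$ we set
$$
I_F(u):=\int\big(|\nabla u|^2+\ind_{\{u>0\}}\big)F+u^2\,\frac{F_r}r\,dX,\qquad
E(v):=\int_{\Sp^{n-1}}|\nabla_\theta v|^2-(n-1)v^2+\ind_{\{v>0\}}.
$$

\subsection{Moving the energy away from the axis}

\begin{lemma}\label{l:move}
If $\int_0^\infty F(r,y)\,r^{n-1}dr=0$ for every $y$, then
$$
|I_F(u)|\le C_F\int_{B_3}g^2+|\nabla_yu|^2.
$$
\end{lemma}

\begin{proof}
Let $f(r,y):=\int_0^1F(tr,y)\,t^{n-1}dt$. By the hypothesis $f$ is a weight, and $nf+rf_r=F$. We use \eqref{e:stat} with $\xi=f\cdot(x,0)$, for which
$$
\dv\xi=F,\qquad\nabla u\cdot D\xi\,\nabla u=f|\nabla_xu|^2+(u+g)\,\nabla f\cdot\nabla u.
$$
Testing $\Delta u=0$ with $(u-\eps)_+f$ and letting $\eps\to0$ gives $\int u\nabla f\cdot\nabla u=-\int f|\nabla u|^2$. Moreover $\nabla f\cdot\nabla u=\frac{f_r}r(u+g)+\nabla_yf\cdot\nabla_yu$. Therefore
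$$
\int\big(|\nabla u|^2+\ind_{\{u>0\}}\big)F=2\int\frac{f_r}r\,(ug+g^2)+g\,\nabla_yf\cdot\nabla_yu-f|\nabla_yu|^2.
$$
Since $2ug=x\cdot\nabla_x(u^2)-2u^2$, an integration by parts yields
$$
2\int\frac{f_r}r\,ug=-\int u^2\Big(f_{rr}+(n+1)\frac{f_r}r\Big)=-\int u^2\,\frac{F_r}r.
$$
Hence $I_F(u)=2\int\frac{f_r}rg^2+g\,\nabla_yf\cdot\nabla_yu-f|\nabla_yu|^2$, and the claim follows.
\end{proof}

\subsection{Slicing}
The \emph{slices} of $u$ are the functions $v_{r,y}(\theta):=u(r\theta,y)/r$.

\begin{lemma}\label{l:slice}
If the weight $F$ vanishes near $\{r=0\}$, then
$$
I_F(u)=\iint F\,E(v_{r,y})\,r^{n-1}\,dr\,dy+\int F\Big(\frac{g^2}{r^2}+|\nabla_yu|^2\Big)dX.
$$
\end{lemma}

\begin{proof}
Write $v=v_{r,y}$. We have $u_r=v+g/r$ and $r\de_rv=g/r$. Thus $|\nabla u|^2=(v+g/r)^2+|\nabla_\theta v|^2+|\nabla_yu|^2$. Integrating by parts in $r$, we get $\int u^2F_r/r\,dX=-\int F\,(nv^2+2vg/r)\,dX$. The two formulas add up to the claim.
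\end{proof}

For the slices we use the following \L ojasiewicz-Simon inequality. A version of it is proved in \cite{CV}; we prove the form that we need in Appendix \ref{s:app}.

\begin{prop}\label{p:LS}
Let $b$ be a cone with isolated singularity. There are $p\in(\frac12,1]$ and $\delta,C>0$ such that, if $\|\tilde v-\tilde b\|_{C^4(\Sp^{n-1})}\le\delta$, then
$$
|E(\tilde v_+)-E(b)|\le C\Big(\|\Delta_\theta\tilde v+(n-1)\tilde v\|_{C^1(\{\tilde v>0\})}+\big\||\nabla_\theta\tilde v|^2-1\big\|_{C^2(\{\tilde v=0\})}\Big)^{2p}.
$$
If $b$ is integrable through rotations, one can take $p=1$.
\end{prop}

\subsection{Conclusion of the proof}
Let $\eta^2:=\Exc_k(u)$. Since $W(u)$ is bounded, we may assume that $\eta$ is small. For $\delta$ and $\eta$ small, (P1) shows that a subspace attaining $\Exc_k(u)$ is close to $L$. After a small rotation of $u$ we may assume that it is $L$. Then $\int_{B_4}g^2+|\nabla_yu|^2\le C\eta^2$.

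Fix a smooth non-increasing function $\psi$, constant on $[0,1]$ and zero on $[2,\infty)$, with $-\int\psi'(\rho)\rho^d\,d\rho=1$. The weight $F_0:=\psi(|X|)$ satisfies $(F_0)_r/r=\psi'(|X|)/|X|$. Hence
\begin{equation}\label{e:F0}
I_{F_0}(u)=-\int_1^2W(u_\rho)\,\psi'(\rho)\rho^d\,d\rho\ge W(u),\qquad I_{F_0}(U)=W(U).
\end{equation}
Take $\kappa\in C_c^\infty((1,2))$ with $\int\kappa(r)r^{n-1}dr=1$, and set $F_1(r,y):=\kappa(r)\int_0^\infty F_0(t,y)t^{n-1}dt$. We apply Lemma \ref{l:move} to $F_0-F_1$ and Lemma \ref{l:slice} to $F_1$, both for $u$ and for $U$. This gives
\begin{equation}\label{e:F1}
|I_{F_0}(u)-W(U)|\le C\eta^2+C\sup_{1\le r\le2,\ |y|\le2}|E(v_{r,y})-E(b)|.
\end{equation}
By (P3), Proposition \ref{p:LS} applies to these slices if $\delta$ is small. In terms of $v=v_{r,y}$, the equations $\Delta u=0$ and $|\nabla u|=1$ read
$$
\Delta_\theta v+(n-1)v=-g_r-\frac{n-1}r\,g-r\Delta_yu\quad\text{in }\{v>0\},
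$$
$$
|\nabla_\theta v|^2-1=-\frac{g^2}{r^2}-|\nabla_yu|^2\quad\text{on }\de\{v>0\}.
$$
By \eqref{e:schauder}, the $C^2$ norms of $h$ and $\nabla_yu$, and so that of $g$, are at most $C\eta$ near the slices. Thus $|E(v_{r,y})-E(b)|\le C\eta^{2p}$, and \eqref{e:loj} follows from \eqref{e:F0} and \eqref{e:F1}. If $\eta=0$, then $u$ is homogeneous and $W(u)=I_{F_0}(u)=W(U)$.\qed

\section{Proof of Theorems \ref{t:main} and \ref{t:var}}\label{s:main}

\subsection{The inequality at a point}
For $k=d-d^*$, let $\mathcal C$ be the family of the $k$-symmetric $1$-homogeneous minimizers in $\R^d$ which are singular at the origin. It is compact, by the $\eps$-regularity theorem of \cite{AC}. Its elements are $k$-cylinders, by dimension reduction \cite{W99}. In particular $\Sing(u)\subset\Sigma_k$ for every minimizer $u$.

\begin{lemma}\label{l:point}
For every $z\in\Sigma_k$ there are $p\in(\frac12,1]$ and $C_0,\rho_0>0$ such that $B_{4\rho_0}(z)\subset D$ and
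\begin{equation}\label{e:point}
e(z,\rho)\le C_0\Exc_k(u_{\rho,z})^p\qquad\text{for all }\rho\le\rho_0.
\end{equation}
In the setting of Theorem \ref{t:main} one can take $p=p(d)$. If the blow-up at $z$ is unique and is a $k$-cylinder whose cross-section is integrable through rotations, one can take $p=1$.
\end{lemma}

\begin{proof}
The set $\mathcal K$ of the $k$-symmetric blow-ups at $z$ is compact in $L^\infty(B_4)$, and possibly empty. Cover it by finitely many open balls with centers $U_i\in\mathcal K$ and with the radii given by Theorem \ref{t:loj}. Let $p$ be the least of the corresponding exponents, or $p=1$ if $\mathcal K=\emptyset$.

If the claim fails, there are $\rho_j\to0$ with $e(z,\rho_j)>j\Exc_k(u_{\rho_j,z})^p$. The excess then tends to zero, so a subsequence of $u_{\rho_j,z}$ converges to some $U\in\mathcal K$. This subsequence eventually lies in the ball around some $U_i$. Since $W(U_i)=W(U)=\Theta(z)$ by the last part of \eqref{e:loj}'s statement in Theorem \ref{t:loj}, this contradicts \eqref{e:loj}.

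For minimizers the Lipschitz constant near the free boundary is dimensional \cite{AC}, and we run the same argument with $\mathcal C$ in place of $\mathcal K$.
\end{proof}

\subsection{Decay of the energy outside a set of dimension $k-1$}

\begin{prop}\label{p:frost}
Let $k\ge1$ and fix $p\in(\frac12,1]$, $C_0$ and $\rho_0$. If $p<1$, fix also $1<q<\frac p{1-p}$. Let $A$ be the set of the free boundary points $z$ which satisfy $B_{4\rho_0}(z)\subset D$ and \eqref{e:point}. Then every $z\in A$, outside a set of Hausdorff dimension at most $k-1$, satisfies
\begin{equation}\label{e:good}
\liminf_{\rho\to0}\Exc_k(u_{\rho,z})=0,\qquad
e(z,\rho)=\begin{cases}O(|\log\rho|^{-q})&\text{if }p<1,\\ O(\rho^{c})\text{ for some }c=c(z)>0&\text{if }p=1.\end{cases}
\end{equation}
\end{prop}

\begin{proof}
The set $A'$ of the points of $A$ where \eqref{e:good} fails is Borel, because $e$ and the excess are Borel in $z$ and continuous in $\rho$. Suppose that $\dim_\HH A'>k-1$. By Frostman's lemma there are $\sigma>0$ and a probability measure $\mu$, with compact support in $A'$, such that $\mu(B_t(X))\le Ct^{k-1+\sigma}$ for all balls. We will show that \eqref{e:good} holds $\mu$-almost everywhere, which is a contradiction.

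Let $M$ be a large integer, depending only on $d$ and $\sigma$. Restricting $\mu$ to a small cube, normalizing and rescaling, we may assume that $\mu([0,1)^d)=1$ and $\rho_0\ge M$. Let $\mathcal D_j$ be the family of the half-open $M$-adic cubes of side $M^{-j}$ with positive measure. We say that $Q\in\mathcal D_j$ is \emph{spread} if
$$
\mu\big(\{z\in Q:\dist(z,P)>M^{-j-1}\}\big)\ge M^{-d}\mu(Q)\quad\text{for every affine $(k-1)$-plane }P.
$$
Let $N_j(z)$ be the number of the indices $0\le i<j$ such that the cube of $\mathcal D_i$ containing $z$ is spread.

\smallskip\noindent\textbf{Step 1. A positive proportion of the scales is spread.}
This is an elementary version of the relation between dimension and local distribution of a measure; compare \cite{SSS}. Suppose that $Q$ is not spread, and let $P$ be a plane for which the condition fails. At most $C_dM^{k-1}$ children of $Q$ meet the $M^{-j-1}$-neighborhood of $P$. The other children, at most $M^d$ in number, have total mass less than $M^{-d}\mu(Q)$. By the Cauchy-Schwarz inequality, the sum over the children $Q'$ of $Q$ satisfies
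$$
\sum_{Q'}\mu(Q')^{1/2}\le\Gamma\mu(Q)^{1/2},\qquad\Gamma:=(1+C_d^{1/2})M^{(k-1)/2}.
$$
If $Q$ is spread, the same sum is at most $M^{d/2}\mu(Q)^{1/2}$. Since $N_j$ is constant on the cubes of $\mathcal D_j$, induction on $j$ gives
$$
\sum_{Q\in\mathcal D_j}M^{-dN_j(Q)/2}\mu(Q)^{1/2}\le\Gamma^j.
$$
Now $\mu(Q)^{1/2}\le CM^{-j(k-1+\sigma)/2}$. If $M^{\sigma/4}\ge1+C_d^{1/2}$, we deduce that $\int M^{-dN_j/2}d\mu\le CM^{-\sigma j/4}$. By Chebyshev's inequality,
\begin{equation}\label{e:many}
\mu\Big(\Big\{N_j<\frac{\sigma j}{4d}\Big\}\Big)\le CM^{-\sigma j/8}.
\end{equation}

\smallskip\noindent\textbf{Step 2. The estimate in a spread cube.}
Set $e_j(z):=e(z,M^{1-j})$ and $\delta_j:=e_j-e_{j+1}\ge0$. Let $Q\in\mathcal D_j$ be spread, let $\ell:=M^{-j}$, and let $\bar\delta_Q$ be the $\mu$-average of $\delta_j$ on $Q$. Fix $z_0\in Q\cap\operatorname{spt}\mu$. The subset of $Q$ where $\delta_j>2M^d\bar\delta_Q$ has measure at most $\frac12M^{-d}\mu(Q)$. So we can choose, one after the other, points $z_1,\dots,z_k\in Q\cap\operatorname{spt}\mu$ with
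$$
\delta_j(z_i)\le2M^d\bar\delta_Q,\qquad\dist\big(z_i,\operatorname{aff}(z_0,\dots,z_{i-1})\big)>\ell/M.
$$
Let $L'$ be the span of the vectors $z_i-z_0$. As in \cite{NV,EE}, the identity $(z_i-z_0)\cdot\nabla u=h_{z_0}-h_{z_i}$ gives
$$
\ell\,|\nabla_{L'}u|\le C\sum_{i=0}^k|h_{z_i}|,\qquad C=C(d,M).
$$
Let $R:=4+\sqrt d$ and take $M\ge2R$. Then $B_{4\ell}(z_0)\subset B_{R\ell}(z_i)$, and \eqref{e:drop} yields $\int_{B_{4\ell}(z_0)}h_{z_i}^2\le(R\ell)^{d+2}\delta_j(z_i)$. Therefore
\begin{equation}\label{e:cube}
\Exc_k(u_{\ell,z_0})\le C\big(\delta_j(z_0)+\bar\delta_Q\big).
\end{equation}

\smallskip\noindent\textbf{Step 3. Iteration along the spread scales.}
Let $T_m(z)$ be the generation of the $m$-th spread cube containing $z$. It is finite almost everywhere by \eqref{e:many}, and each set $\{T_m=j\}$ is a union of spread cubes of $\mathcal D_j$. Define
$$
a_m:=\int e_{T_m(z)}(z)\,d\mu(z),\qquad Y_m(z):=\Exc_k\big(u_{M^{-T_m(z)},z}\big).
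$$
We integrate \eqref{e:cube} over these cubes and sum. Since $T_{m+1}\ge T_m+1$, we obtain
$$
\int Y_m\,d\mu\le C\int(e_{T_m}-e_{T_m+1})\,d\mu\le C(a_m-a_{m+1}).
$$
In particular $\sum_mY_m<\infty$ almost everywhere, which gives the first part of \eqref{e:good}. By \eqref{e:point} and Jensen's inequality,
$$
a_{m+1}\le\int e_{T_m+1}\,d\mu\le C_0\int Y_m^p\,d\mu\le C(a_m-a_{m+1})^p,
$$
so Lemma \ref{l:seq} applies to $(a_m)$. If $N_j(z)\ge m$, then $e_j(z)\le e_{T_m(z)}(z)$. Taking $m=\lceil\sigma j/(4d)\rceil$ and using \eqref{e:many}, we get
$$
\int e_j\,d\mu\le a_m+CM^{-\sigma j/8}.
$$
If $p<1$, the right-hand side is at most $Cj^{-p/(1-p)}$. Then $\sum_i2^{iq}e_{2^i}$ is integrable, hence finite almost everywhere, and $e_j(z)=O(j^{-q})$ by monotonicity. If $p=1$, the right-hand side is at most $C2^{-cj}$, and $\sum_j2^{cj/2}e_j$ is integrable. In both cases \eqref{e:good} holds $\mu$-almost everywhere.
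\end{proof}

\subsection{Conclusion of the proof}
The excess is bounded, so the exponent in \eqref{e:point} can always be decreased. By Lemma \ref{l:point}, $\Sigma_k$ is thus covered by countably many sets $A$ as in Proposition \ref{p:frost} with $p<1$. In the setting of Theorem \ref{t:main} we can use the same $p(d)$ and $q(d)$ for all of them. Let $\mathcal N$ be the union of their exceptional sets, together with those of the sets $A$ with $p=1$ and rational $C_0,\rho_0$. Then $\dim_\HH\mathcal N\le k-1$.

Let $z\in\Sigma_k\setminus\mathcal N$. By Lemma \ref{l:uniq} the blow-up $U_z$ is unique and \eqref{e:rate} holds. It is $k$-symmetric by \eqref{e:good}, so it is a $k$-cylinder; let $L_z$ be its axis. This proves (i). Claim (ii) follows in the same way from the case $p=1$.

To prove (iii), note that for every $k$-cylinder $U$ there is $c(U)>0$ with
\begin{equation}\label{e:nondeg}
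\|U(\cdot+\xi)-U\|_{L^\infty(B_1)}\ge c(U)\dist(\xi,L)\qquad\text{for }|\xi|\le1.
\end{equation}
Otherwise, by compactness, there is $\xi\in\R^n\setminus\{0\}$ such that either $\de_\xi b=0$ or $b(\cdot+\xi)=b$ in $B_1$. Both are impossible, since $b$ is singular only at the origin.

For an integer $m\ge2$ let $\varpi(\rho):=|\log\rho|^{-1/m}$. Let $G_m$ be the set of $z\in\Sigma_k\setminus\mathcal N$ such that $B_{1/m}(z)\subset D$, $c(U_z)\ge1/m$, and $\|u_{\rho,z}-U_z\|_{L^\infty(B_1)}\le m\varpi(\rho)$ for $\rho<1/m$. These sets cover $\Sigma_k\setminus\mathcal N$. Take $z,z'\in G_m$ with $\rho:=|z'-z|$ small, and let $\xi:=(z'-z)/\rho$. Since $u_{\rho,z}(\cdot+\xi)=u_{\rho,z'}$, the function $f:=U_z(\cdot+\xi)-U_{z'}$ satisfies $|f|\le C\varpi(\rho)$ in $B_4$. By homogeneity,
$$
f(X)-\tfrac12f(2X)=U_z(X+\xi)-U_z(X+\xi/2),
$$
so \eqref{e:nondeg} gives $\dist(\xi,L_z)\le C\varpi(\rho)$. It follows that $|U_z-U_{z'}|\le C\varpi(\rho)$ in $B_4$. We then apply \eqref{e:nondeg} to $U_z$ and the unit vectors of $L_{z'}$. Altogether,
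$$
\dist(z'-z,L_z)\le C\rho\,\varpi(\rho),\qquad\dist(L_z,L_{z'})\le C\varpi(\rho).
$$
So, near each of its points, $G_m$ is a graph over a subset of a $k$-plane, and the planes $L_z$ define a Whitney $1$-jet with modulus $C\varpi$. Whitney's extension theorem gives (iii).\qed

\section{Proof of Theorem \ref{t:cyl}}\label{s:cyl}

Let $U(x,y)=b(x)$ be as in Theorem \ref{t:cyl}. Since $b$ is stable, $n\ge5$ by \cite{CJK,JS}. We can therefore fix $\beta$ with
$$
\max\{1,\gamma\}<\beta<\tfrac{n-2}2,\qquad\beta(\beta+2-n)<\lambda_1.
$$
We measure the deviation of $u$ from a cylinder with axis $L$ by
$$
\omega_L[u]:=r^\beta\big(|g|+r|\nabla_yu|\big).
$$
We define $\omega_{L'}[u]$ in the same way for every $k$-dimensional subspace $L'$, and set
$$
\mathsf m(u):=\min_{L'}\,\sup_{B_4}\omega_{L'}[u].
$$
We will use three properties of these quantities. Since $\beta>1$, on bounded sets $\omega_{L'}[u]$ is a Lipschitz function of $L'$. Since $r^{-1-\beta}\in L^2(B_4)$,
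\begin{equation}\label{e:excm}
\Exc_k(u)\le C\,\mathsf m(u)^2.
\end{equation}
Finally, if $u_j\to U$, then $\omega_L[u_j]\to0$ locally uniformly. This follows from (P3) away from $L$, and from $\omega_L[u_j]\le Cr^\beta$ near $L$.

\subsection{Two Liouville theorems}

\begin{lemma}\label{l:nonlin}
If $v\in\cS_\Lambda(\R^d)$ and $|v-U|\le r^{-\beta}$, then $v=U$.
\end{lemma}

\begin{proof}
Since $v$ is Lipschitz, $|v-U|\le C(1+r)^{-\beta}$. In particular $v_{\rho,z}\to U$ as $\rho\to\infty$, for every $z$ and uniformly in $z\in L$. So all the densities of $v$ are at most $W(U)=|\{U>0\}\cap B_1|<|B_1|$, and $v$ is a viscosity solution by (P2).

Every $X\in\{v>0\}$ lies within distance $C(1+r)^{-\beta}$ of $\{U>0\}$. This is clear for bounded $r$. For large $r$, let $X'$ be a nearest point of $\overline{\{U>0\}}$, and suppose $X'\ne X$. By (P3), $v$ grows at a rate at least $\frac12$ along the segment from $X$ to $X'$, while $v(X')\le Cr^{-\beta}$.

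Let $V_\lambda(x,y):=\lambda b^+(x/\lambda)$. Since $b^+$ is Lipschitz, the previous remarks give
\begin{equation}\label{e:sep}
V_\lambda-v\ge c\lambda(1+r/\lambda)^{-\gamma}-C(1+r)^{-\beta}\qquad\text{in }\overline{\{v>0\}}.
\end{equation}
As $\gamma<\beta$, the right-hand side is positive everywhere if $\lambda$ is large. It is also positive for large $r$, locally uniformly in $\lambda>0$. Let $\lambda_*$ be the least $\lambda\ge0$ such that $v\le V_{\lambda'}$ for all $\lambda'>\lambda$, and suppose that $\lambda_*>0$. Then there are $\lambda_j\to\lambda_*$ and points $X_j$, at bounded distance from $L$, with $v(X_j)>V_{\lambda_j}(X_j)$. We translate along $L$ and pass to the limit using (P1). We obtain a solution $v'\le V:=V_{\lambda_*}$ which satisfies the hypotheses of the lemma, and a point $X\in\overline{\{v'>0\}}$ with $v'(X)=V(X)$.

The function $V-v'$ is non-negative and superharmonic in $\{V>0\}$. If it vanished on a component, $b^+$ would be harmonic in a component of $\{b^+>0\}$. This component would then be unbounded, contradicting \eqref{e:sep} for $v'$. Hence $V>v'$ in $\{V>0\}$, and $X$ lies on both free boundaries. By Hopf's lemma, $v'\le(1-\eps)V$ near $X$ for some $\eps>0$. Since $|\nabla V(X)|\le1$, this contradicts (P2). Thus $\lambda_*=0$ and $v\le U$.

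For the opposite inequality let $V_\lambda:=\lambda b^-(x/\lambda)$. Then $v-V_\lambda$ is bounded below, in $\overline{\{V_\lambda>0\}}$, by the right-hand side of \eqref{e:sep}. If the sliding stops at $\lambda_*>0$, the same argument gives $v'\ge(1+\eps)V$ near a common free boundary point, again contradicting (P2).
\end{proof}

Next we linearize. Let $O$ be $B_4$ or $\R^d$. Suppose that $u_j\to U$ locally uniformly in $O$, and that $\omega_L[u_j]\le\eps_j$ with $\eps_j>0$. Let $h_j,g_j$ be the functions $h,g$ associated with $u_j$. By \eqref{e:schauder}, a subsequence of $(h_j,g_j,\nabla_yu_j)/\eps_j$ converges to a triple $(h,g,w)$, in $C^2$ up to the free boundary and locally in $O\setminus L$. The functions $h,w_1,\dots,w_k$ are Jacobi fields on $U$, and passing to the limit in the corresponding relations for $u_j$ we get
\begin{equation}\label{e:triple}
h=g+y\cdot w,\qquad X\cdot\nabla w=\nabla_yh,\qquad r\de_rw-w=\nabla_yg,\qquad|g|+r|w|\le r^{-\beta}.
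\end{equation}

\begin{lemma}\label{l:lin}
Let $(h,g,w)$ be as above.
\begin{enumerate}[(i)]
\item If $O=\R^d$, then $g=0$ and $w=0$.
\item If $O=B_4$ and $h=0$, then $w_i=c_i\cdot\nabla b$ for some $c_1,\dots,c_k\in\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (ii), \eqref{e:triple} shows that $w$ is $0$-homogeneous and $g$ is $1$-homogeneous, and we extend them to $\{U>0\}$ by homogeneity. In both cases $|g|+r|w|\le Cr^{-\beta}(1+|X|)^{1+\beta}$.

Let $\varphi\in C_c^\infty(\R^k)$, and let $f:=w_i*\varphi$ be the convolution in $y$. It is a Jacobi field, and $\de_r(f/r)=r^{-2}\,g*\de_i\varphi$. Integrating this identity from $r$ to $1$ when $r<1$, we find that everywhere
\begin{equation}\label{e:conv}
|f|\le C_\varphi\,r^{-\beta}(1+|X|)^{1+\beta}.
\end{equation}
Let $\zeta\in C_c^\infty(\R^d\setminus L)$. By Hardy's inequality in $r$, the bound $\lambda_1>-(n-2)^2/4$ and the equation for $f$,
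$$
\int_{\{U>0\}}|\nabla_y(f\zeta)|^2\le\int_{\{U>0\}}|\nabla(f\zeta)|^2-\int_{\de\{U>0\}}H(f\zeta)^2=\int_{\{U>0\}}f^2|\nabla\zeta|^2.
$$
By \eqref{e:conv}, a cut-off at distance $t$ from $L$ costs $O(t^{n-2-2\beta})$, which tends to zero with $t$. Hence $\int_{B_R}|\nabla_yf|^2\le CR^{-2}\int_{B_{2R}}f^2$, the integrals being over $\{U>0\}$. The $y$-derivatives of $f$ have the same form as $f$, so we can iterate:
$$
\int_{B_R}|\nabla_y^mf|^2\le C_{m,\varphi}\,R^{d+2-2m}\qquad\text{for }R\ge1.
$$
Thus $\nabla_y^mf=0$ when $2m>d+2$. As $\varphi$ is arbitrary, $w_i$ is a polynomial in $y$.

Suppose that $w_i\ne0$. Let $\ell$ be its degree in $y$, and let $\phi(x)$ be a non-zero $y$-derivative of $w_i$ of order $\ell$. Then $\phi$ is a Jacobi field on $b$. It has the form $w_i*\varphi$, so $|\phi|\le Cr^{-\beta}$ for $r\le1$.

In case (ii), $\phi$ is homogeneous of degree $-\ell$, so $\ell\le\beta<\frac{n-2}2$. By non-resonance, $\ell=0$ and $w_i=c_i\cdot\nabla b$.

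In case (i), $w_i$ is bounded in $y$, so $\ell=0$ and $|\phi|\le Cr^{-\beta}$ for all $r>0$. The $j$-th Fourier coefficient of $\phi(r,\cdot)$ is a combination of $r^{m_-}$ and $r^{m_+}$, where $m_\pm$ are the roots of $m(m+n-2)=\lambda_j$. By the choice of $\beta$ we have $m_-<-\beta<m_+$. So all the coefficients vanish, a contradiction. Hence $w=0$. Then $g=h$ is a Jacobi field independent of $y$ with $|g|\le r^{-\beta}$, and it vanishes for the same reason.
\end{proof}

\subsection{Non-concentration and decay}

\begin{lemma}\label{l:conc}
Let $u_j\in\cS_\Lambda(B_4)$ converge uniformly to $U$, with $\omega_L[u_j]\le m_j$ in $B_4$ and $0<m_j\to0$. If $X_j=(x_j,y_j)\in B_1$ and $x_j\to0$, then $\omega_L[u_j](X_j)/m_j\to0$.
\end{lemma}

\begin{proof}
Suppose that $\omega_L[u_j](X_j)\ge cm_j$ along a subsequence. Set
$$
s_j:=\max\big\{|x_j|,m_j^{1/(1+\beta)}\big\},\qquad\eps_j:=m_js_j^{-1-\beta}\le1,\qquad v_j:=(u_j)_{s_j,(0,y_j)}.
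$$
Then $\omega_L[v_j]\le\eps_j$ in $B_{3/s_j}$, and $\omega_L[v_j]\ge c\eps_j$ at the point $X_j':=(x_j/s_j,0)\in\overline B_1$. In particular $|\de_r(v_j/r)|\le r^{-2-\beta}$. Integrating from $r$ to $1/s_j$, we get
$$
|v_j-U|\le r^{-\beta}+r\|u_j-U\|_{L^\infty(B_4)}\qquad\text{in }B_{1/s_j}.
$$
By (P1) and Lemma \ref{l:nonlin}, $v_j\to U$ locally uniformly. Hence $\omega_L[v_j](X_j')\to0$, and so $\eps_j\to0$. This forces $s_j=|x_j|$ for large $j$, so that $X_j'$ is at distance $1$ from $L$. The linearization of $v_j$ then produces a triple on $O=\R^d$ with $|g|+|w|\ge c$ at a limit point of $X_j'$. This contradicts Lemma \ref{l:lin}(i).
\end{proof}

\begin{lemma}\label{l:decay}
There are $\delta,C>0$ such that, if $u\in\cS_\Lambda(B_8)$ and $\|u-U\|_{L^\infty(B_8)}\le\delta$, then
$$
\mathsf m(u_{1/8})^2\le\tfrac12\,\mathsf m(u)^2+C\int_{B_4}h^2.
$$
\end{lemma}

\begin{proof}
Otherwise there are $u_j\to U$ for which the inequality fails with $C=j$. Let $m_j:=\mathsf m(u_j)$, which tends to zero. By scaling,
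$$
\mathsf m\big((u_j)_{1/8}\big)=8^{1+\beta}\min_{L'}\sup_{B_{1/2}}\omega_{L'}[u_j]\le8^{1+\beta}m_j.
$$
Hence $m_j>0$ and $\|h_j\|_{L^2(B_4)}=o(m_j)$. The subspaces attaining $m_j$ converge to $L$, so after small rotations we may assume that they equal $L$. We linearize with $\eps_j=m_j$. By Lemma \ref{l:lin}(ii), $\de_{y_i}u_j/m_j\to c_i\cdot\nabla b$.

Let $L_j$ be spanned by the vectors $(-m_jc_i,\mathbf e_i)$, where $\mathbf e_1,\dots,\mathbf e_k$ is the standard basis of $\R^k$. Then $\nabla_{L_j}u_j=o(m_j)$ and $h_j=o(m_j)$ locally uniformly in $B_4\setminus L$. Since $\omega_{L_j}[u_j]\le C(|h_j|+|\nabla_{L_j}u_j|)$, the same is true of $\omega_{L_j}[u_j]$. Moreover $\omega_{L_j}[u_j]\le Cm_j$ in all of $B_4$, by the Lipschitz dependence on the subspace. We rotate $L_j$ to $L$ and apply Lemma \ref{l:conc}. This gives $\sup_{B_1}\omega_{L_j}[u_j]=o(m_j)$. Thus $\mathsf m((u_j)_{1/8})=o(m_j)$, a contradiction.
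\end{proof}

\subsection{Conclusion of the proof}
Let $z=0$, so that $\Theta(0)=W(U)$. Set
$$
u^j:=u_{8^{-j}},\qquad m_j:=\mathsf m(u^j),\qquad e_j:=e(0,8^{1-j}),\qquad\delta_j:=e_j-e_{j+1}.
$$
Since $U$ is a blow-up, after a rescaling we may assume that $\|u^0-U\|_{L^\infty(B_8)}$, $m_0$ and $e_0$ are as small as we like. Let $\delta$ be admissible in Theorem \ref{t:loj} and in Lemma \ref{l:decay}, and suppose that
\begin{equation}\label{e:close}
\|u^j-U\|_{L^\infty(B_8)}\le\delta
\end{equation}
for $0\le j<J$. For these $j$, Lemma \ref{l:decay} with \eqref{e:drop}, and Theorem \ref{t:loj} with \eqref{e:excm}, give
$$
m_{j+1}^2\le\tfrac12m_j^2+C_1\delta_j,\qquad e_{j+1}\le W(u^j)-W(U)\le Cm_j^{2p}.
$$
The numbers $a_j:=m_j^2+(C_1+1)e_j$ therefore satisfy
$$
a_j-a_{j+1}\ge\tfrac12m_j^2+\delta_j,\qquad a_{j+1}\le C(a_j-a_{j+1})^p.
$$
By \eqref{e:drift}, \eqref{e:drop} and Lemma \ref{l:seq},
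$$
\|u^{J-1}-u^0\|_{L^2(B_1)}\le C\sum_{j<J}\delta_j^{1/2}\le Ca_0^{1-\frac1{2p}},
$$
with $C$ independent of $J$. The functions $u^j$ are uniformly Lipschitz, and $\|u^J-U\|_{L^\infty(B_8)}=8\|u^{J-1}-U\|_{L^\infty(B_1)}$. So \eqref{e:close} holds for $j=J$, provided the initial quantities are small enough. By induction it holds for all $j$. Lemma \ref{l:seq} now gives $e_j\le Cj^{-p/(1-p)}$ if $p<1$, and exponential decay if $p=1$. We conclude by Lemma \ref{l:uniq}.\qed

\section{The De Silva-Jerison cones: proof of Corollary \ref{c:DJ}}\label{s:DJ}

Write $x=(x',t)\in\R^{n-1}\times\R$, $s:=|x'|$, $\tau:=t/s$ and $N:=n-2\ge5$. Then $b=b_n=sZ(\tau)$ on $\{b>0\}=\{|\tau|<\tau_0\}$, with $Z$ even. A direct computation gives
\begin{equation}\label{e:lap}
\Delta\big(s^mG(\tau)\big)=s^{m-2}\big[(1+\tau^2)G''-(2m+N-2)\tau G'+m(m+N-1)G\big].
\end{equation}
For $m=1$ this says that $(1+\tau^2)Z''=-Nb_s$, where $b_s=Z-\tau Z'$ and $b_t=Z'$. Since $(b_s)'=-\tau Z''$, we obtain
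\begin{equation}\label{e:Z}
b_s=Z(0)(1+\tau^2)^{N/2},\qquad Z''=-NZ(0)(1+\tau^2)^{N/2-1},\qquad N\tau_0^2<2.
\end{equation}
The last inequality follows from the second identity and $Z(\tau_0)=0$.

\subsection{Strict stability and non-resonance}
On $\de\Omega$ we have $H=N\tau_0$. For $w=s^mG(\tau)$, with $G$ positive and even, we have there
$$
\de_\nu w/w=-m\tau_0+(1+\tau_0^2)\,G'(\tau_0)/G(\tau_0).
$$
We test $w$ against the first eigenfunction. If $\Delta w\le0$ and $\de_\nu w\ge Hw$, and one of the two inequalities is strict, we get $\lambda_1>m(m+N)$. The same holds with all the inequalities reversed. We use three functions.
\begin{itemize}
\item The function $w=-b_{tt}=-Z''/s$ is harmonic, has degree $-1$, and $\de_\nu w/w=(N-1)\tau_0<H$.
\item For $N=5$, the function $w=s^{-2}(1+2\tau^2)$ is harmonic by \eqref{e:lap}. Since $\tau_0^2<\frac12$, we have $\de_\nu w/w=2\tau_0+4\tau_0\frac{1+\tau_0^2}{1+2\tau_0^2}>H$.
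\item For $N\ge6$, the function $w=s^{-2}(1+\tau^2)^{N/2-1}$ satisfies $\de_\nu w=Hw$ and $\Delta w=(N\tau^2+4-N)\,w/r^2<0$.
\end{itemize}
It follows that
$$
-N^2/4<-2(N-2)<\lambda_1<-(N-1).
$$
So $b$ is strictly stable, and $\lambda_1\ne-\ell(N-\ell)$ for the integers $1\le\ell<N/2$.

It remains to see that $\lambda_1$ is the only negative eigenvalue and that the kernel is spanned by the $\de_ib$. We separate variables, using the spherical harmonics of degree $j$ in $x'/s$. For each $j$ we get a Sturm-Liouville problem on $[-\tau_0,\tau_0]$. For $j=0$, the function $b_t$ has eigenvalue $0$ and exactly one zero, so $0$ is the second eigenvalue. For $j=1$, the function $b_s$ has eigenvalue $0$ and is positive, so $0$ is the first eigenvalue. For $j\ge2$ the potential is strictly larger, so all the eigenvalues are positive. Hence $b$ is non-resonant.

\subsection{Strict barriers in large dimension}
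We take $\gamma:=N/3$, with $N\ge12$ large.

\smallskip\noindent\textbf{The upper barrier.}
Let $\sigma:=(1+s^4)^{1/4}$ and $b^+:=b(\sigma,t)$, where $b$ is viewed as a function of $(s,t)$. With $q:=s/\sigma\in[0,1)$ we have $\sigma'=q^3$ and $\sigma\sigma''=3q^2(1-q^4)$. Since $\sigma'\le1$, we have $0<|\nabla b^+|\le1$ on the free boundary. We use $\Delta b=0$ and $sb_{ss}=-\frac{N\tau^2}{1+\tau^2}b_s$, evaluated at $(\sigma,t)$, together with \eqref{e:Z}:
$$
\Delta b^+=\frac{b_s}\sigma\Big[\frac{N\tau^2}{1+\tau^2}(1-q^6)+3q^2(1-q^4)-N(1-q^2)\Big]\le\frac{b_s}\sigma(1-q^2)(12-N)\le0.
$$
Finally, $b^+-b\ge Z(0)(\sigma-s)\ge c(1+r)^{-3}\ge c(1+r)^{-\gamma}$ in $\{b>0\}$.

\smallskip\noindent\textbf{The lower barrier.}
As in \cite{DJ}, we subtract a decaying homogeneous function. Let $\psi:=s^{-\gamma}\cosh(\gamma\tau)$, and let $b^-:=(b-\psi)_+$ in $\{b>0\}$ and $b^-:=0$ elsewhere. We have $\psi\ge r^{-\gamma}$, and $\Delta\psi\le0$ in $\{b>0\}$ by \eqref{e:lap}. We check the free boundary condition for $\tau\ge0$. Let $\kappa:=\gamma\tanh(\gamma\tau)$. Where $b=\psi$,
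$$
\nabla b^-=\big(b_s+Z(\gamma+\tau\kappa),\ Z'-Z\kappa\big),\qquad\text{so}\qquad|\nabla b^-|^2\ge|\nabla b|^2+Z\big(\gamma^2Z+2|Z'|\kappa\big).
$$
In the rest of the proof, constants and the relation $\approx$ are independent of $N$. By \eqref{e:Z}, $b_s\approx Z(0)$, $|Z''|\approx NZ(0)$ and $|Z'|\approx NZ(0)\tau$. The conditions $Z(\tau_0)=0$ and $|\nabla b|(\tau_0)=1$ then give $\tau_0\approx Z(0)\approx N^{-1/2}$. Hence
$$
(|\nabla b|^2)'=2|Z''|\,(\tau b_s+|Z'|)\le CN^{1/2}|Z'|,\qquad\text{and so}\qquad1-|\nabla b|^2\le CN^{1/2}Z.
$$
For $\tau\le\tau_0/2$ we have $Z\ge Z(0)/2$ by concavity, and $\gamma^2Z\ge cN^{3/2}$. For $\tau\ge\tau_0/2$ we have $|Z'|\kappa\ge cN$. Thus $|\nabla b^-|\ge1$ on the free boundary when $N$ is large.

Both $b^+$ and $b^-$ are Lipschitz and at bounded distance from $b$, so their dilations converge to $b$.\qed

\appendix
\section{Lyapunov-Schmidt reduction: proof of Proposition \ref{p:LS}}\label{s:app}

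In this appendix all the derivatives are on the sphere. We first write $E$ as an analytic functional on a fixed domain, and then follow \cite{S83}.

\subsection{Parametrization}
Let $\vartheta:=1-|\nabla b|^2$ on $\overline\Omega$. It vanishes on $\de\Omega$, so $|\vartheta|\le Cb$. For $w$ small in $C^{2,1/2}(\overline\Omega)$ define
$$
\Phi(\theta,t):=\frac{\theta-t\nabla b(\theta)}{|\theta-t\nabla b(\theta)|},\qquad\Phi_w(\theta):=\Phi(\theta,w(\theta)),\qquad v_w\circ\Phi_w:=b+\vartheta w.
$$
The map $\Phi_w$ is a diffeomorphism of $\overline\Omega$ onto the closure of a domain $\Omega_w$. The function $v_w$ is positive in $\Omega_w$ and vanishes on $\de\Omega_w$. We extend it by zero and set $\mathcal F(w):=E(v_w)$.

Let $\tilde v$ be as in Proposition \ref{p:LS}, and consider the equation $\tilde v(\Phi(\theta,t))-b(\theta)-\vartheta(\theta)t=0$. For $\tilde v=\tilde b$ it is solved by $t=0$, where the $t$-derivative of the left-hand side is $-1$. By the implicit function theorem it has a solution $t=w(\theta)$ which is small in $C^3(\overline\Omega)$. The set $\{\tilde v=0\}$ is a normal graph over $\de\Omega$, so it equals $\Phi_w(\de\Omega)$. Hence $\tilde v_+=v_w$.

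\subsection{The first and the second variation}
When $w$ varies in the direction $\varphi$, the derivative of $v=v_w$ at a fixed point of the sphere is the function $v'$ given by
$$
v'\circ\Phi_w=\big(\vartheta-\nabla v(\Phi_w)\cdot\de_t\Phi(\theta,w)\big)\varphi.
$$
In particular $v'=\varphi$ at $w=0$. The boundary moves with normal velocity $v'/|\nabla v|$. By Hadamard's formula,
$$
\delta\mathcal F(w)[\varphi]=-2\int_{\Omega_w}\big(\Delta v+(n-1)v\big)v'+\int_{\de\Omega_w}\frac{1-|\nabla v|^2}{|\nabla v|}\,v'=:\int_\Omega M_1(w)\varphi+\int_{\de\Omega}M_2(w)\varphi,
$$
where $M_1$ and $M_2$ are obtained by the change of variables $\Phi_w$. The operator $M_1(w)$ is affine in $\nabla^2w$. Its coefficients, the function $M_2(w)$ and the integrand of $\mathcal F$ depend smoothly on $\theta$, and extend holomorphically in $(w,\nabla w)$ to a fixed neighborhood of zero. Hence $\mathcal F$ and
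$$
\mathcal M:=(M_1,M_2)\colon C^{2,1/2}(\overline\Omega)\to C^{0,1/2}(\overline\Omega)\times C^{1,1/2}(\de\Omega)
$$
are analytic near $0$. Moreover, $\|\mathcal M(w)\|$ is bounded by a constant times the sum of the two norms in Proposition \ref{p:LS}. So it is enough to prove that
\begin{equation}\label{e:LSF}
|\mathcal F(w)-\mathcal F(0)|\le C\|\mathcal M(w)\|^{2p}.
\end{equation}
Both $\Delta v+(n-1)v$ and $1-|\nabla v|^2$ vanish at $w=0$, in $\Omega$ and on $\de\Omega$ respectively. Therefore $\mathcal M(0)=0$ and
$$
D\mathcal M(0)\varphi=2\big(-\Delta\varphi-(n-1)\varphi,\ \de_\nu\varphi-H\varphi\big).
$$
This Robin problem is symmetric and Fredholm of index zero. Its kernel $K$ consists of the traces of the $1$-homogeneous Jacobi fields.

\subsection{The reduction}
Let $P$ be the $L^2(\Omega)$-projection on $K$, and consider the map $w\mapsto\mathcal M(w)+(Pw,0)$. If its differential at $0$ vanishes on $\varphi$, then testing with $K$ gives $P\varphi=0$; so $\varphi\in K$, and $\varphi=0$. The differential is thus invertible, and the map has an analytic local inverse $\Psi$. The function $G(\kappa):=\mathcal F(\Psi(\kappa,0))$ is analytic near $0\in K$.

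Given $w$, let $w_*:=\Psi(Pw,0)$. Since $\Psi$ is Lipschitz, $\|w-w_*\|\le C\|\mathcal M(w)\|$. Hence $\|\mathcal M\|\le C\|\mathcal M(w)\|$ on the segment from $w$ to $w_*$, and
$$
|\mathcal F(w)-G(Pw)|\le C\|\mathcal M(w)\|^2,\qquad|\nabla G(Pw)|\le C\|\mathcal M(w_*)\|\le C\|\mathcal M(w)\|.
$$
By the \L ojasiewicz inequality \cite{Loj}, $|G(\kappa)-G(0)|\le C|\nabla G(\kappa)|^{2p}$ near $0$ for some $p\in(\frac12,1]$. This proves \eqref{e:LSF}.

Suppose finally that $b$ is integrable through rotations. For a rotation $R$ close to the identity, write $b\circ R=v_{w_R}$. Then $\mathcal M(w_R)=0$, so $w_R=\Psi(Pw_R,0)$ and $G(Pw_R)=G(0)$. By integrability, $R\mapsto Pw_R\in K$ is a submersion at the identity. Hence $G$ is constant near $0$, and \eqref{e:LSF} holds with $p=1$.\qed

\begin{thebibliography}{99}
\bibitem{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).
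\bibitem{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004).
\bibitem{CV} M. Carducci, B. Velichkov, \emph{Uniqueness of one-phase cones with isolated singularity}, arXiv:2609.35175.
\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Uniqueness of blowups and \L ojasiewicz inequalities}, Ann. of Math. 182 (2015).
\bibitem{DS} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011).
\bibitem{DJ} D. De Silva, D. Jerison, \emph{A singular energy minimizing free boundary}, J. Reine Angew. Math. 635 (2009).
\bibitem{DJS} D. De Silva, D. Jerison, H. Shahgholian, \emph{Inhomogeneous global minimizers to the one-phase free boundary problem}, arXiv:2106.14576.
\bibitem{EE} N. Edelen, M. Engelstein, \emph{Quantitative stratification for some free-boundary problems}, Trans. Amer. Math. Soc. 371 (2019).
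\bibitem{ES} N. Edelen, G. Sz\'ekelyhidi, \emph{A Liouville-type theorem for cylindrical cones}, arXiv:2301.05967.
\bibitem{ERZ} M. Engelstein, D. Restrepo, Z. Zhao, \emph{On the asymptotic properties of solutions to one-phase free boundary problems}, arXiv:2511.08393.
\bibitem{ESV} M. Engelstein, L. Spolaor, B. Velichkov, \emph{Uniqueness of the blow-up at isolated singularities for the Alt-Caffarelli functional}, Duke Math. J. 169 (2020); arXiv:1801.09276.
\bibitem{FTW1} B. Firester, R. Tsiamis, Y. Wang, \emph{Uniqueness of cylindrical tangent cones $C_{p,q}\times\R$}, arXiv:2507.22373.
\bibitem{FTW2} B. Firester, R. Tsiamis, Y. Wang, \emph{Area-minimizing capillary cones}, arXiv:2601.18794.
\bibitem{JS} D. Jerison, O. Savin, \emph{Some remarks on stability of cones for the one-phase free boundary problem}, Geom. Funct. Anal. 25 (2015).
\bibitem{KN} D. Kinderlehrer, L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa 4 (1977).
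\bibitem{KW} D. Kriventsov, G. S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, Comm. Pure Appl. Math. 78 (2025).
\bibitem{Loj} S. \L ojasiewicz, \emph{Ensembles semi-analytiques}, IHES notes (1965).
\bibitem{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).
\bibitem{OAI} OpenAI, \emph{The critical dimension for one-phase Bernoulli minimizers}, preprint (2026), github.com/openai/math.
\bibitem{SSS} T. Sahlsten, P. Shmerkin, V. Suomala, \emph{Dimension, entropy and the local distribution of measures}, J. London Math. Soc. 87 (2013).
\bibitem{S83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{S93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).
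\bibitem{S94} L. Simon, \emph{Uniqueness of some cylindrical tangent cones}, Comm. Anal. Geom. 2 (1994).
\bibitem{S95} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in Differential Geometry II (1995).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, arXiv:2012.02065.
\bibitem{W98} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998).
\bibitem{W99} G. S. Weiss, \emph{Partial regularity for a minimum problem with free boundary}, J. Geom. Anal. 9 (1999).
\end{thebibliography}

\end{document}
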